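\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PII}{(P_{\rm II})}
\newcommand{\HII}{(H_{\rm II})}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Rot}{{\mathsf R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Borel summability and parametric Stokes phenomena for 2-parameter
solutions of the second Painlev\'e equation with a large parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the 2-parameter formal solutions of the second Painlev\'e
equation with a large parameter are Borel summable off the $P$-Stokes curves,
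uniformly on a neighborhood in phase space that does not depend on the large
parameter. We express their Voros coefficient by Bernoulli polynomials, and we
prove two connection formulas for the Borel sums: one for the parametric Stokes
phenomenon and one for crossing a $P$-Stokes curve. When one free parameter
vanishes, the first is the formula that Iwaki obtained under a summability
assumption.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

In the exact WKB analysis of Painlev\'e equations due to Aoki, Kawai and Takei
\cite{KT1,AKT,KT2}, the general solution is represented by a divergent formal
solution with two free parameters. One would like to know that it has a Borel
sum, and how this sum jumps when the independent variable or a parameter of the
equation moves. We answer both questions for
\[
\PII:\quad \frac{d^2\lambda}{dt^2}=\eta^2(2\lambda^3+t\lambda+c).
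\]

Our starting point is Iwaki's paper \cite{I1} on 1-parameter solutions of
$\PII$. He computed the Voros coefficient, which compares the normalization at
a $P$-turning point with the normalization at infinity. \emph{Assuming Borel
summability}, he deduced that the free parameter of the former is multiplied by
$1+e^{2\pi ic\eta}$ when $\arg c$ crosses $\pi/2$. He treated other regions of
$t$ in \cite{I2}, and the third Painlev\'e equation in \cite{I3}, where the
required summability is stated as a conjecture.

Borel summability in $\eta$ is known for 0-parameter solutions. See Kamimoto
and Koike \cite{KK}, Nikolaev \cite{N}, and the recent treatment of all six
equations by Alameddine, Laub and Marchal \cite{ALM}; resurgence for
$(P_{\rm I})$ is proved in \cite{AMNO}. We know of no such result for
2-parameter solutions. For the related series of $(P_{\rm I})$ given by
topological recursion, summability is still a hypothesis in \cite{IT}. The
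summability results of \cite{Co,Bi} and the connection formulas of
\cite{Ka,ILTZ} concern a different limit, in which $\eta^{2/3}t\to\infty$ while
$c\eta$ stays fixed.

Let $u$ be a root of $2u^3+tu+c=0$ and put $\Delta=6u^2+t$. Let $\tau$ be a
$P$-turning point, that is, a zero of $\Delta$. A 2-parameter solution has the form
\begin{equation}\label{eq:intro}
\lambda(t,c,\eta;\alpha,\beta)
=u+\eta^{-1/2}\Delta^{-1/4}\bigl(\alpha e^{\Phi}+\beta e^{-\Phi}\bigr)+\cdots,
\qquad \Phi=\eta\phi+E\log(\eta\kappa),
\end{equation}
where
\[
E=2\alpha\beta,\qquad \phi=\int_\tau^t\sqrt\Delta\,dt,\qquad
\kappa=\frac{8u\Delta^{5/2}}{c}.
\]
In Section 2 we define two normalizations, $\lambda_\tau$ and $\lambda_\infty$.
For $\beta=0$ they are the two solutions of \cite{I1}. They come from power
series $\Lambda_0$ and $\Lambda_\infty$ in $(x,y,\eta^{-1})$ by a substitution
$x=\eta^{-1/2}\alpha e^{\Theta}$, $y=\eta^{-1/2}\beta e^{-\Theta}$, where
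$\Theta=\Phi+O(\eta^{-1})$ is convergent. In this section $\eta>0$, $c\neq0$,
and, as in \cite{I1}, $\lambda_\infty$ is normalized where $u\to\infty$ and
$\sqrt\Delta\sim2u$.

\begin{theo}[Voros coefficient]\label{thA}
We have
$\lambda_\tau(t,c,\eta;\alpha,\beta)
=\lambda_\infty(t,c,\eta;\alpha e^{W},\beta e^{-W})$ with $W=W(c\eta,E)$, where
\begin{equation}\label{eq:W}
W(a,E)=-\sum_{n\ge2}\frac{(-1)^nB_n(E+\frac12)}{n(n-1)}\,a^{1-n}
\end{equation}
and $B_n$ is the $n$-th Bernoulli polynomial.
\end{theo}

The case $E=0$ is \cite[Theorem 1.1]{I1}. When $\re c=0$, the $P$-Stokes curves
cut the Riemann surface of $u$ into three \emph{inner} regions, adjacent to
$u=0$, and six \emph{outer} regions, adjacent to $u=\infty$ (Lemma \ref{geom}).

\begin{theo}[Borel summability]\label{thB}
Suppose that $(t,u)$ is not on a $P$-Stokes curve. If $\re c\ne0$, then
$\Lambda_0$ and $\Lambda_\infty$ are Borel summable in $\eta$, locally uniformly
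in $(t,c)$ and uniformly on a bidisc $|x|,|y|<\rho$. If $\re c=0$, the same holds
for $\Lambda_0$ in the inner regions and for $\Lambda_\infty$ in the outer
regions, where we take $\sqrt\Delta\sim2u$. The resulting sums
$\cS\lambda_\tau$ and $\cS\lambda_\infty$ are holomorphic solutions of $\PII$.
\end{theo}

The radius $\rho$ does not depend on $\eta$. Thus $E$ may be of order $\eta$,
and for large $\eta$ every solution whose data $(\lambda,\eta^{-1}d\lambda/dt)$
at $t$ lie in a fixed neighborhood of $(u,0)$ is such a Borel sum. For $\beta=0$
the theorem says that each term of the 1-parameter transseries is Borel summable,
and that the series of their sums converges for
$|\alpha\eta^{-1/2}e^{\eta\phi}|<\rho$.

\begin{theo}[Connection formula for the parametric Stokes phenomenon]\label{thC}
Let $\arg c_0=\pi/2$, and let $(t,u)$ be off the $P$-Stokes curves for $c_0$.
Denote by $\cS^{\pm}$ the Borel sum for $c$ near $c_0$ with $\pm\re c>0$,
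continued analytically in $c$. Put
\[
\gamma=1+e^{2\pi i(c\eta+2\alpha\beta)}.
\]
{\rm(i)} In an outer region, with $\sqrt\Delta\sim2u$,
\[
\cS^+\lambda_\infty(\alpha,\beta)=\cS^-\lambda_\infty(\alpha,\beta),\qquad
\cS^+\lambda_\tau(\alpha,\beta)=\cS^-\lambda_\tau(\gamma\alpha,\gamma^{-1}\beta).
\]
{\rm(ii)} In an inner region,
\[
\cS^+\lambda_\tau(\alpha,\beta)=\cS^-\lambda_\tau(\alpha,\beta),\qquad
\cS^+\lambda_\infty(\alpha,\beta)=\cS^-\lambda_\infty(\gamma^{-1}\alpha,\gamma\beta).
\]
\end{theo}

Setting $\beta=0$ in (i) gives the connection formula of \cite{I1}, now without
any assumption.

\begin{theo}[Connection formula on $P$-Stokes curves]\label{thD}
Let $\re c\neq0$, and let $\ell$ be a $P$-Stokes curve oriented away from $\tau$.
Choose the branches so that $\phi<0$ on $\ell$, and so that $\arg\kappa$ and
$\arg(u\Delta^{-5/4})$ tend to $0$ as $t\to\tau$ on $\ell$. Then the sum
$\cS\lambda_\tau(\alpha,\beta)$ on the right of $\ell$ continues analytically to
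the sum $\cS\lambda_\tau(\tilde\alpha,\tilde\beta)$ on the left, where
$\tilde E=2\tilde\alpha\tilde\beta$ and
\begin{equation}\label{eq:D}
\tilde E=E+\frac1{2\pi i}\log\Bigl(1+\frac{2\sqrt\pi\,\beta}{\Gamma(1+E)}\Bigr),
\qquad
\frac{\tilde\beta}{\Gamma(1+\tilde E)}=\frac{\beta}{\Gamma(1+E)} .
\end{equation}
This holds for large $\eta$ when $(x,y)$ lies, at the crossing point, in a small
bidisc independent of $\eta$.
\end{theo}

The logarithm in \eqref{eq:D} is the branch that vanishes at $\beta=0$, where
the formula becomes $\tilde\alpha=\alpha-i/(2\sqrt\pi)$. In particular
summability fails on $\ell$, so for $\re c\ne0$ the range of $t$ in
Theorem \ref{thB} is optimal. A formula of this shape was derived for
$(P_{\rm I})$ by Takei \cite{T2} from a WKB computation of Stokes multipliers;
see also \cite{BSSV,SV,IM}. What we add is a proof that the Borel sums of
$\PII$ obey it.

Our construction follows Takei's formal reduction to Birkhoff normal form
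\cite{T1}; see \cite{T3} for his approach to its analytic meaning through
elliptic functions. Computing a Voros coefficient from a difference equation is
the method of \cite{T4,I1}. Integrating the Borel transformed equation along
trajectories is the idea of Koike and Sch\"afke (see \cite{I4,KK,N}). To use it
for two parameters we let the trajectories depend on the action $xy$, which
avoids any loss of derivatives. For Theorem \ref{thD} we show that the parametric
Stokes phenomenon forces a functional equation, namely the pentagon identity
familiar from wall-crossing \cite{KS}. This leaves one unknown function, which
the classical Ablowitz--Segur formula determines.

\section{2-parameter solutions and the $P$-Stokes geometry of $\PII$}

\subsection{Notation and a preliminary reduction}

We write $\PII$ as
\[
\HII:\quad \frac{d\lambda}{dt}=\eta\nu,\qquad
\frac{d\nu}{dt}=\eta(2\lambda^3+t\lambda+c),
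\]
and from now on allow complex $\eta$, and also $c=0$. Let
$\Sigma_c=\{(t,u):2u^3+tu+c=0,\ \Delta\neq0\}$. We use $(t,c)$ as local
coordinates on the union of these curves. Put $\delta=\Delta^{1/4}$ and
$r=\delta^2$, and let $z$ be a local primitive of $r\,dt$.

As $t\to\infty$, either $u=-c/t+\cdots$ or $u^2\sim-t/2$. We call these the
\emph{ends} $0$ and $\infty$, and write $\star$ for either of them. Near an end,
$u$ and $\delta$ are convergent Puiseux series in $1/t$ that are holomorphic in
$c$, also at $c=0$, and $|z|\asymp|t|^{3/2}$. Estimates at an end are meant in
sectors, uniformly for bounded $c$.

Define $\psi$ by $e^{2\psi}=(2u+r)/(2u-r)$. For $c\ne0$ we have
$\tanh\psi=r/2u$ and $\cosh^2\psi=4u^3/c$. Direct calculation gives
\begin{equation}\label{eq:phi}
\phi=\tfrac23tr+2c\psi,\qquad \partial_c\phi=2\psi,\qquad
\kappa=-\frac{8r^5}{2u^2+t}=16c\,\frac{\sinh^5\psi}{\cosh\psi},
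\end{equation}
where the branch of $\psi$ vanishes at $\tau$.

All our constructions are homogeneous under complex scalings, with the degrees
\[
u,\lambda:\tfrac13,\qquad t,\nu:\tfrac23,\qquad x,y,X,Y:\tfrac12,\qquad
c,z,\phi,\kappa,\eta^{-1}:1,\qquad \alpha,\beta:0 .
\]
We put $a=c\eta$, $I=xy$ and $L=x\partial_x-y\partial_y$. The \emph{weight} of
$x^iy^j$ is $i-j$. For a unit $g$ of weight $0$ we put $\Rot_g(x,y)=(gx,y/g)$.
The same notation is used for the variables $X,Y$.

\begin{prop}\label{red}
There is a change of variables $(X,Y)\mapsto(\lambda,\nu)$, holomorphic near
$X=Y=\eta^{-1}=0$, with value $(u,0)$ there and
$d\lambda\wedge d\nu=-2\,dX\wedge dY$, which takes $\HII$ to
\begin{equation}\label{eq:red}
\frac{dX}{dz}=\eta\,\Omega(z,XY)X+\eta^{-1}F_1,\qquad
\frac{dY}{dz}=-\eta\,\Omega(z,XY)Y+\eta^{-1}F_2 .
\end{equation}
Here $(F_1,F_2)=(\partial_YG_1,-\partial_XG_1)$ for a holomorphic function
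$G_1(z,c,X,Y,\eta^{-1})$, and $\Omega(z,I)=1+2k_2I+O(I^2)$ with
$k_2\,dz=d\log\kappa$. Near an end these functions are Puiseux series in $1/t$,
holomorphic on a fixed polydisc in $(X,Y,\eta^{-1})$, and
\begin{gather}
\Omega-1=O(I/z),\qquad \Omega-1-2k_2I=O(I^2/z^2),\qquad F_i=O(z^{-3/2}),
\label{eq:est}\\
\delta(\lambda-u)=X+Y+O(z^{-1/2}),\qquad \nu/\delta=X-Y+O(z^{-1/2}).\notag
\end{gather}
\end{prop}

\begin{proof}
Write $V_H=\partial_YH\,\partial_X-\partial_XH\,\partial_Y$. The substitution
$\lambda=u+\delta^{-1}(X+Y)$, $\nu=\delta(X-Y)$ turns $\HII$ into the flow, in
the time $z$, of the Hamiltonian
\[
\eta f+\tfrac12\epsilon_3(Y-X)+\tfrac12(\epsilon_4-3\epsilon_3^2)(Y^2-X^2),
\qquad f=XY+\epsilon_3(X+Y)^3+\epsilon_4(X+Y)^4 ,
\]
where $\epsilon_3=u\delta^{-5}$ and $\epsilon_4=\delta^{-6}/4$. At both ends
$\epsilon_3=O(z^{-1/2})$ and $\epsilon_4=O(z^{-1})$, and their $z$-derivatives
are $O(z^{-3/2})$.

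Next apply the map $B$ of Lemma \ref{birk}. The Hamiltonian becomes
$\eta k(XY)+G$, with $G(0,0)=0$ and $G=\frac12\epsilon_3(Y-X)+O(z^{-1})$. Put
$\Omega=k'$. The estimates for $\Omega$ follow from Lemma \ref{birk}, and
$k_2\,dz=(\frac32\Delta^{-1}-30u^2\Delta^{-2})\,dt=d\log\kappa$.

Since $B$ commutes with the exchange of $X$ and $Y$, the function $G$ is odd
under this exchange. So it has no part of weight $0$, and
\[
\chi=\Omega^{-1}L^{-1}G=-\tfrac12\epsilon_3(X+Y)+O(z^{-1})
\]
is holomorphic and satisfies $V_\chi k=-G$. Finally apply $\exp(\eta^{-1}V_\chi)$.
It changes $\eta k+G$ into
\[
\eta k+\eta^{-1}\int_0^1s\,(V_\chi G)\circ\exp(s\eta^{-1}V_\chi)\,ds ,
\]
and its dependence on $z$ adds a term $\eta^{-1}O(z^{-3/2})$. By the expansions
of $G$ and $\chi$, $V_\chi G$ is $O(z^{-3/2})$ up to a term independent of
$(X,Y)$, which we discard.
\end{proof}

\subsection{2-parameter solutions of $\HII$}

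We work with formal power series in $x,y,\eta^{-1}$ whose coefficients are
holomorphic in $(t,c)$. Let $\m$ be the ideal $(x,y,\eta^{-1})$, and let
\[
D=\partial_z+\eta\,\Omega(z,I)L .
\]

\begin{defi}\normalfont
A \emph{normalizing series} is a pair $X,Y\in\m$ with
$\partial(X,Y)/\partial(x,y)=1$ that satisfies \eqref{eq:red} with $D$ in place
of $d/dz$. We write $\bL=(\Lambda,N)$ for the corresponding pair $(\lambda,\nu)$.
\end{defi}

We shall often use that $\eta^{-1}\partial_z+U$ is invertible on formal series
when $U$ is a unit. For example, $Df=0$ forces $f$ to have weight $0$ and to be
independent of $z$.

\begin{lemm}\label{uniq}
Two normalizing series differ by composition with $\Rot_g$, where
$g=g(c,I,\eta^{-1})$ is a unit independent of $t$.
\end{lemm}

\begin{proof}
Let $(P,Q)$ be the composite of one with the inverse of the other. Then
$DP=\eta\Omega(z,PQ)P$ and $DQ=-\eta\Omega(z,PQ)Q$. Hence $D(PQ)=0$, and $PQ$ has
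weight $0$. The part of $P$ of weight $n$ is annihilated by
$\eta^{-1}\partial_z+n\Omega(z,I)-\Omega(z,PQ)$, so it vanishes for $n\ne1$. Thus
$P=gx$, and likewise $Q=\tilde gy$. The Jacobian is $\partial_I(Ig\tilde g)=1$,
so $g\tilde g=1$. The equation for $P$ now gives $\partial_zg=0$.
\end{proof}

\begin{prop}\label{exist}
Near each end $\star$ there is a unique normalizing series $\bL_\star$ with
$(X,Y)\to(x,y)$ coefficientwise. The coefficients of $X-x$, $Y-y$ and
$\eta(XY-I)$ are convergent Puiseux series of order $O(z^{-1/2})$. They are
holomorphic in $c$, also at $c=0$. Moreover $(X,Y)\equiv(x,y)$ modulo $\eta^{-1}$.
\end{prop}

\begin{proof}
Put $X=x+\xi_1$ and $Y=y+\xi_2$, and introduce a third unknown $j$. Define
$\Omega_1=\Omega_1(z,I,\eta^{-1}j)=O(z^{-1})$ by
$\eta[\Omega(z,I+\eta^{-1}j)-\Omega(z,I)]=j\Omega_1$. With $\Omega=\Omega(z,I)$,
consider the system
\begin{equation}\label{eq:ext}
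\begin{aligned}
(D-\eta\Omega)\xi_1&=j\Omega_1X+\eta^{-1}F_1,\\
(D+\eta\Omega)\xi_2&=-j\Omega_1Y+\eta^{-1}F_2,\\
Dj&=YF_1+XF_2 .
\end{aligned}
\end{equation}
On each weight the left-hand side acts as $\partial_z+n\eta\Omega$ with
$n\in\mathbb Z$. For $n\neq0$ we invert it formally. For $n=0$ we integrate from
$\star$, which takes $O(z^{-3/2})$ to $O(z^{-1/2})$. If $\xi,j\in\m$ are known
modulo $\m^p$, the first two equations give $\xi$ modulo $\m^{p+1}$, and then the
third gives $j$ modulo $\m^{p+1}$. This produces a solution with coefficients as
stated. The recursion preserves $\xi\equiv j\equiv0$ modulo $\eta^{-1}$, because
$y\partial_yG_1-x\partial_xG_1$ has no part of weight $0$.

By \eqref{eq:ext}, $D(XY-I-\eta^{-1}j)=0$. The limit at $\star$ gives
$XY=I+\eta^{-1}j$, so \eqref{eq:red} holds. Both $D$ and \eqref{eq:red} preserve
area. Hence $D$ annihilates the Jacobian, which therefore equals its limit $1$.
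Uniqueness follows from Lemma \ref{uniq}.
\end{proof}

By the same recursion the coefficients continue analytically along any path in
$\Sigma_c$. By uniqueness $\bL_\star$ is homogeneous, and replacing $\delta$ by
$i\delta$ amounts to the change of variables $(z,x,y)\mapsto(-z,iy,ix)$. Put
\[
\vartheta_\star(t,c,I)=\int_\star^z(\Omega-1-2k_2I)\,dz,\qquad
\Theta_\star=\Phi+\eta\,\vartheta_\star(t,c,\alpha\beta/\eta).
\]
The function $\vartheta_\star=O(I^2)$ is holomorphic near $I=0$, and
$\partial_z\Theta_\star=\eta\,\Omega(z,\alpha\beta/\eta)$. So the substitution
\begin{equation}\label{eq:sub}
x=\eta^{-1/2}\alpha e^{\Theta_\star},\qquad y=\eta^{-1/2}\beta e^{-\Theta_\star}
\end{equation}
turns $\bL_\star$ into a formal solution of $\HII$.

\begin{defi}\normalfont
The \emph{2-parameter solutions} $\lambda_\tau$ and $\lambda_\infty$ are obtained
by the substitution \eqref{eq:sub} in $\Lambda_0$ and $\Lambda_\infty$,
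respectively.
\end{defi}

They are series \eqref{eq:intro} in $\eta^{-1/2}$ whose coefficients are
polynomials in $\alpha e^\Phi$ and $\beta e^{-\Phi}$, that is, instanton-type
solutions as in \cite{AKT,T1}. The name $\lambda_\tau$ is justified at the end of
Section 3.

\subsection{$P$-Stokes geometry of $\PII$}

A \emph{$\theta$-trajectory} is a curve in $\Sigma_c$ on which
$\im(e^{-i\theta}z)$ is constant. The $P$-Stokes curves are the $0$-trajectories
that issue from $P$-turning points. A point is \emph{$\theta$-regular} if its
$\theta$-trajectory tends to an end in both directions. For $c\ne0$ put $v=4u^3/c$.

\begin{lemm}\label{geom}
Let $c\neq0$ and $\theta_0\equiv\arg(ic)\bmod\pi$. The $\theta_0$-trajectories
that issue from $P$-turning points (the \emph{edges}) cut $\Sigma_c$ into nine
domains, each mapped by $\phi$ onto a half-plane. We call the $P$-turning points
on the boundary of such a half-plane its \emph{vertices}.

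{\rm(i)} Three \emph{inner} half-planes are adjacent to the end $0$. Each has two
vertices, and its unbounded edges lie over $0<v<1$. The branches of $\psi$ that
vanish at the two vertices tend to $\pi i/2$ and $-\pi i/2$ at the end.

{\rm(ii)} Six \emph{outer} half-planes surround the end $\infty$. They have
alternately one and two vertices. All bounded edges have length $2\pi|c|$.

{\rm(iii)} A point of a half-plane $H$ is $\theta$-regular unless $\theta$ is,
modulo $\pi$, the direction of the segment joining it to a vertex of $H$. A point
of an edge is $\theta$-regular for all $\theta\not\equiv\theta_0$.
\end{lemm}

\begin{proof}
The map $u\mapsto v$ is a triple covering branched at the ends, and
$\Delta\,dt^2=\frac49c^2(1-1/v)^3dv^2$. On the $v$-sphere this differential has a
triple zero, a pole of order $3$ at $0$, and a pole of order $4$ at $\infty$. By
the structure theorem for quadratic differentials \cite{St}, the critical
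trajectories divide the sphere into half-planes, strips, ring domains and domains
with dense trajectories. A pole of order $n\geq 3$ carries $n-2$ half-planes, and
each boundary component of a strip or ring domain contains a zero.

By \eqref{eq:phi}, $|\re(\phi/c)|$ is single-valued and vanishes at $v=1$. It is
constant on $\theta_0$-trajectories, but not on any open set. So only half-planes
occur, one at $0$ and two at $\infty$. A half-plane with $n$ bounded sides
contains $n+1$ of the five sectors at $v=1$. Hence there is exactly one bounded
edge, a loop. Each side of the loop contains a half-plane, so the loop separates
the poles. On $0<v<1$, $\psi$ and $\phi/c$ are purely imaginary. This segment is
therefore the edge that goes to $0$, and along it $\psi$ runs from $0$ to
$\pm\pi i/2$.

Now lift to $\Sigma_c$. The two limits of $\psi$ in an inner half-plane are
different, since one branch of $\phi$ cannot vanish at both vertices. So the two
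branches of $\phi$ differ by $2\pi ic$. This proves (i) and (ii). For (iii), a
straight line transversal to the boundary of $H$ meets it once. Unless it hits a
vertex, it enters the adjacent half-plane and stays there.
\end{proof}

\section{The Voros coefficient for 2-parameter solutions}

Let $c\ne0$. Continue $\bL_0$, $\vartheta_0$ and all branches along a path from
the end $0$ to an end $\star$, where $\star=0$ is allowed. Compare the result
with the series normalized at the terminal end. By Lemma \ref{uniq} and
Proposition \ref{exist},
\begin{equation}\label{eq:g}
\bL_0=\bL_\star\circ\Rot_g,\qquad g\equiv1\bmod\eta^{-1}.
\end{equation}
We define the \emph{Voros coefficient} of the path by
\[
{\mathcal W}=\log g+\eta(\vartheta_0-\vartheta_\star),\qquad I=E/2\eta .
\]
The parameters of the two solutions are related by
$(\alpha,\beta)\mapsto(\alpha e^{\mathcal W},\beta e^{-\mathcal W})$. The series
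$\mathcal W$ is independent of $t$ and has degree $0$, so
${\mathcal W}={\mathcal W}(a,E)\in a^{-1}\mathbb C[E][[a^{-1}]]$. The following
theorem contains Theorem \ref{thA}.

\begin{theo}\label{voros}
If $\star=0$, then ${\mathcal W}=0$. If $\star=\infty$ and $r\sim2\sigma u$ there,
with $\sigma=\pm1$, then ${\mathcal W}=\sigma W(a,\sigma E)$.
\end{theo}

\begin{proof}
By the symmetry $\delta\mapsto i\delta$ we may assume $\sigma=1$. We use the
B\"acklund transformation ${\mathcal B}:(\lambda,\nu)\mapsto(\check\lambda,\check\nu)$
of \cite{JM}, given by
\begin{equation}\label{eq:back}
\check\lambda=-\lambda+\frac{c-\frac12\eta^{-1}}{\nu-\lambda^2-\frac t2},\qquad
\check\nu+\check\lambda^2+\tfrac t2=-\bigl(\nu-\lambda^2-\tfrac t2\bigr).
\end{equation}
It takes $\HII$ to the same system with parameter $c-\eta^{-1}$. It preserves
area, and it fixes $(u,0)$ modulo $\eta^{-1}$.

Consider the following primitives of $\Omega\,dz$:
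\[
\Xi_0=\phi+2I\log\kappa+\vartheta_0,\qquad
\Xi_\infty=\phi+2I\log\kappa+\vartheta_\infty+(c+2I)\log c .
\]
Near its own end, each is holomorphic at $c=0$. For $\Xi_0$ this is clear from
\eqref{eq:phi}. For $\Xi_\infty$ use $ce^{2\psi}=u(2u+r)^2$ and $c\kappa=8ur^5$.
Put $d_\star=\eta[\Xi_\star(c-\eta^{-1})-\Xi_\star(c)]$. Both
${\mathcal B}\circ\bL_\star(c)$ and $\bL_\star(c-\eta^{-1})\circ\Rot_{\exp d_\star}$
conjugate $D$ to the shifted system, and they have the same Jacobian. The proof
of Lemma \ref{uniq} gives
\begin{equation}\label{eq:m}
{\mathcal B}\circ\bL_\star(c)=\bL_\star(c-\eta^{-1})\circ\Rot_{m_\star\exp d_\star},
\end{equation}
with $m_\star=m_\star(c,I,\eta^{-1})$ independent of $t$. The degrees of
$\exp d_0$ and $\exp d_\infty$ are $0$ and $-1$. So $m_0$ has degree $0$ and
$m_\infty$ has degree $1$.

Insert \eqref{eq:m} in the second equation of \eqref{eq:back}, and take the part
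of weight $1$. This expresses $m_\star\exp d_\star$ as a quotient of two series
whose coefficients are holomorphic at $c=0$. Their constant terms are
$(2u-r)/\delta$ and $(2u+r)/\delta$, and the latter does not vanish at $c=0$.
Hence the coefficients of $m_\star$ are holomorphic at $c=0$. By homogeneity,
$m_0$ is constant and $m_\infty$ is linear in $(c,I,\eta^{-1})$. Modulo $\m$ we have
\[
m_\star\exp d_\star\equiv e^{-2\psi},\qquad d_0\equiv-2\psi,\qquad
d_\infty\equiv-2\psi-\log c-1 .
\]
Therefore
\begin{equation}\label{eq:m0}
m_0=1,\qquad m_\infty=e\,c\,(1+\mu/a),
\end{equation}
where $\mu$ is an affine function of $E$.

Now apply $\mathcal B$ to \eqref{eq:g}. We get
$g(c-\eta^{-1})\exp d_0=g(c)\,m_\star\exp d_\star$. For $\star=0$ this says
${\mathcal W}(a-1,E)={\mathcal W}(a,E)$, so ${\mathcal W}=0$. For $\star=\infty$ it says
\[
{\mathcal W}(a-1,E)-{\mathcal W}(a,E)
=1+(a-1+E)\log\Bigl(1-\frac1a\Bigr)+\log\Bigl(1+\frac\mu a\Bigr).
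\]
The left-hand side is $O(a^{-2})$, which forces $\mu=E-\frac12$. The equation has
at most one solution in $a^{-1}\mathbb C[E][[a^{-1}]]$. It is satisfied by
$\log G_+$, where
\begin{equation}\label{eq:G}
G_+(a,E)=\frac{\sqrt{2\pi}\,a^{a+E}e^{-a}}{\Gamma(a+E+\frac12)},
\end{equation}
and the Stirling expansion of $\log G_+$ is \eqref{eq:W}.
\end{proof}

Thus $\bL_0$ and $\vartheta_0$ depend only on the point and on $\delta$, not on
the path. The same holds for $\bL_\infty$ and $\vartheta_\infty$ once $\sigma$ is
fixed. From \eqref{eq:G} we get $W(a,E)=W(a+E,0)+E-(a+E)\log(1+E/a)$. Separating
the powers of $\eta$ at fixed $I$ gives, for $\sigma=1$,
\begin{equation}\label{eq:split}
\log g=W\bigl(\eta(c+2I),0\bigr),\qquad
\vartheta_0-\vartheta_\infty=2I-(c+2I)\log(1+2I/c).
\end{equation}

For $\beta=0$, the term linear in $\alpha$ of the solution normalized at $\star$ is
$\alpha R_{\rm odd}^{-1/2}\exp\bigl(\eta\phi+\int_\star^t(R_{\rm odd}-\eta r)\,dt\bigr)$,
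in the notation of \cite{I1}. The integral from the end $0$ to $\tau$ is half the
Voros coefficient of a path that goes from this end around $\tau$ and back, so it
vanishes. Hence for $\beta=0$ our $\lambda_\tau$ and $\lambda_\infty$ are those of
\cite{I1}.

\section{Borel summability and the parametric Stokes phenomena of $\PII$}

\subsection{Borel summability of the normalizing series}

Let the coefficients of $f=\sum_{n\ge0}f_n\eta^{-n}$ depend holomorphically on
parameters, and put $f_B=\sum_{n\ge1}f_n\zeta^{n-1}/(n-1)!$. We say that $f$ is
\emph{summable in the direction $\theta$} at a value of the parameters if the
following holds uniformly in a neighborhood of this value. The series $f_B$
converges near $\zeta=0$ and extends holomorphically to
$\{{\rm dist}(\zeta,e^{i\theta}\mathbb R_{\ge0})<\varepsilon\}$, with a bound
$Ce^{R|\zeta|}$. Its sum is
\[
\cS_\theta f=f_0+\int_0^{e^{i\theta}\infty}e^{-\eta\zeta}f_B\,d\zeta,\qquad
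\re(e^{i\theta}\eta)>R ,
\]
and $\cS=\cS_0$. As usual, $\cS_\theta$ commutes with products, with derivatives
in the parameters, with substitution into convergent series, and with substitution
of summable series for the parameters. For $\bL_\star$ the parameters are
$(t,c,x,y)$, taken at $x=y=0$.

\begin{theo}\label{sum}
Let $p\in\Sigma_{c_*}$ be $\theta$-regular, where $c_*=0$ is allowed, and let
$\star$ be an end of its $\theta$-trajectory. Then $\bL_\star$, continued along
the trajectory, is summable at $p$ in the direction $\theta$.
\end{theo}

\begin{proof}
By scaling we may take $\theta=0$. Let $z=0$ at $t=t(p)$. We assume that $\star$
is reached as $z\to+\infty$; the other case is symmetric. Write
$\langle z\rangle=1+|z|$.

\emph{Step 1: a coordinate that depends on the action.}
At the ends, $z={\rm const}\cdot t^{3/2}+O(\log t)$. Hence, for $c$ near $c_*$,
the inverse map of $z$ is defined on a region
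${\mathcal N}=\{|\im z|<\varepsilon_0(1+|\re z|)\}$ with values in $\Sigma_c$. The
estimates \eqref{eq:est} hold on $\mathcal N$, with $\langle z\rangle$ in place of
$z$, on a fixed polydisc. Put
\[
Z=\int_0^z\Omega(z',I)\,dz' .
\]
Fix small $\varepsilon,\varepsilon_1>0$. For $|\im Z|<\varepsilon$ and small $I$,
the map $z\mapsto Z-\int_0^z(\Omega-1)\,dz'$ is a contraction of the disc
$|z-Z|\le\varepsilon_1\langle Z\rangle$, which lies in $\mathcal N$. So $z$ is a
holomorphic function of $(Z,c,I)$, with $z=Z$ at $I=0$ and
$\langle z\rangle\asymp\langle Z\rangle$. In the variables $(Z,x,y)$ we have
$D=\Omega\,(\partial_Z+\eta L)$, and \eqref{eq:ext} becomes
\begin{equation}\label{eq:extZ}
\begin{aligned}
(\partial_Z+\eta(L-1))\xi_1&=\Omega^{-1}(j\Omega_1X+\eta^{-1}F_1),\\
(\partial_Z+\eta(L+1))\xi_2&=\Omega^{-1}(-j\Omega_1Y+\eta^{-1}F_2),\\
(\partial_Z+\eta L)j&=\Omega^{-1}(YF_1+XF_2).
\end{aligned}
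\end{equation}
No derivative in $I$ occurs here, so $I$ is only a parameter.

\emph{Step 2: norms.}
Let $\rho>0$ be small and put $R=\rho^{-2}$. Constants $C$ will not depend on
$\rho$. Consider the convex domain
\[
{\mathcal D}=\{(Z,\zeta):|\im Z|+{\rm dist}(\zeta,\mathbb R_{\ge0})<\varepsilon\}.
\]
Let $f$ be a series in $\eta^{-1}$ such that $f_0$ and $f_B$ are holomorphic for
$(Z,\zeta)\in\mathcal D$, $|c-c_*|<\varepsilon$ and $|I|<\rho^2$. With suprema over
this set, put
\[
|f|_\mu=\sup\langle Z\rangle^\mu|f_0|
+\int_0^\infty e^{-Rs}\sup_{|\zeta|=s}\langle Z\rangle^\mu|f_B|\,ds .
\]
For $f=\sum_{n\ge0}x^nf^{[n]}+\sum_{n>0}y^nf^{[-n]}$, with $f^{[n]}$ of this kind, put
\[
\|f\|_\mu=\sum_{n\in\mathbb Z}\rho^{|n|}\,|f^{[n]}|_\mu .
\]
These norms define Banach spaces. By the mean value property in $\zeta$, a finite
norm gives an exponential bound for $f_B$ on smaller domains, and hence
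summability. Convolution along segments and $|xy|<\rho^2$ give
$\|f\tilde f\|_{\mu+\tilde\mu}\le\|f\|_\mu\|\tilde f\|_{\tilde\mu}$. Also
$\|x\|_0=\|y\|_0=\rho$ and $\|\eta^{-1}\|_0=\rho^2$.

\emph{Step 3: the linear operators.}
For an integer $n\ne0$, the formal solution of $(\partial_Z+n\eta)f=h$ has $f_0=0$ and
\[
f_B(Z,\zeta)=\frac1nh_0\Bigl(Z-\frac\zeta n\Bigr)
+\frac1n\int_0^\zeta h_B\Bigl(Z-\frac{\zeta-s}n,s\Bigr)\,ds .
\]
The path is the segment from $(Z-\zeta/n,0)$ to $(Z,\zeta)$, which lies in
$\mathcal D$. Since $\langle Z\rangle\le\langle Z-w\rangle\langle w\rangle$, we get
\[
|f|_\mu\le|h|_\mu\int_0^\infty e^{-Rs}(1+s)^\mu\,ds\le C|h|_\mu ,
\]
uniformly in $n$. For $n=0$ we integrate along horizontal lines at fixed $\zeta$.
In the equations for $\xi$ we use $\int_{+\infty}^Z$, which is bounded from
$|\cdot|_{3/2}$ to $|\cdot|_0$. In the equation for $j$ we use
\begin{equation}\label{eq:blend}
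\frac1{1+e^{-Z}}\int_{+\infty}^Z+\frac1{1+e^{Z}}\int_{-\infty}^Z ,
\end{equation}
which is bounded from $|\cdot|_{3/2}$ to $|\cdot|_{1/2}$. This operator inverts
$\partial_Z$ only on functions with total integral zero; Step 5 takes care of that.

\emph{Step 4: the fixed point.}
Applying these operators to the right-hand sides of \eqref{eq:extZ} defines a map
$(\xi,j)\mapsto(\xi',j')$. Consider it on the closed set
\[
\|\xi\|_0\le\rho,\qquad \|j\|_{1/2}\le\rho^{1/2},\qquad \xi,j\in\m .
\]
Expand $F_i/\Omega$ in powers of $X,Y,\eta^{-1}$, and $\Omega_1/\Omega$ in powers
of $\eta^{-1}j$. By Cauchy's estimates, they are bounded and Lipschitz in these
arguments for the norms $\|\cdot\|_{3/2}$ and $\|\cdot\|_1$ respectively,
uniformly in $\rho$. Hence
\[
\|\xi'\|_0\le C\rho^{3/2},\qquad \|j'\|_{1/2}\le C\rho .
\]
For the differences of two points of the set, marked by dots, we get
\[
\|\dot\xi'\|_0\le C\bigl(\rho^{1/2}\|\dot\xi\|_0+\rho\|\dot\jmath\|_{1/2}\bigr),\qquad
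\|\dot\jmath'\|_{1/2}\le C\|\dot\xi\|_0 .
\]
For small $\rho$ the map preserves the set and contracts the norm
$\|\xi\|_0+\rho^{1/2}\|j\|_{1/2}$. So it has a fixed point.

\emph{Step 5: the fixed point is the formal solution.}
Let $(\hat\xi,\hat\jmath)$ be the solution of Proposition \ref{exist}. Its
coefficients are $O(z^{-1/2})$ as $z\to+\infty$. Those of $\hat\jmath=\eta(XY-I)$
are also $O(z^{-1/2})$ as $z\to-\infty$. Indeed, by Lemma \ref{uniq}, $\bL_\star$
differs from the series normalized at that end by some $\Rot_g$, and $\Rot_g$
preserves $I$. These estimates survive re-expansion in $(Z,x,y)$, because the
coefficients of $z-Z$ in powers of $I$ are $O(Z)$, while each $z$-derivative gains
a factor $z^{-1}$.

So the part of $\hat\jmath$ of weight $0$ is the integral of its derivative from
$+\infty$ and also from $-\infty$. It is therefore given by \eqref{eq:blend}. Thus
$(\hat\xi,\hat\jmath)$ satisfies the fixed point equations coefficientwise. By
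induction on the power of $\m$, as in Proposition \ref{exist}, it equals the
Taylor series of the fixed point.

Near $Z=0$ we return to $(t,c,x,y)$ and to $(\lambda,\nu)$ by holomorphic
substitutions, which preserve summability.
\end{proof}

By homogeneity, rotating $\zeta$ is equivalent to scaling $(t,c,x,y)$. So
summability holds also in nearby directions, and the sums in nearby directions are
analytic continuations of each other.

We define $\cS_\theta\lambda_\tau$ and $\cS_\theta\lambda_\infty$ by the
substitution \eqref{eq:sub} in $\cS_\theta\Lambda_0$ and $\cS_\theta\Lambda_\infty$.
They solve $\PII$, since $\cS_\theta\bL_\star$ satisfies the same differential
equations as $\bL_\star$. If $\alpha e^\Phi$ and $\beta e^{-\Phi}$ are regarded as
bounded parameters, \eqref{eq:sub} is convergent in $\eta^{-1/2}$. So the same
functions result from summing the integral and the half-integral powers of $\eta$
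in \eqref{eq:intro} directly.

\subsection{The connection formula for the parametric Stokes phenomena}

\begin{cor}\label{both}
If $\re(e^{-i\theta}c)\ne0$, then $\bL_0$ and $\bL_\infty$ are summable in the
direction $\theta$ at every $\theta$-regular point. For $\sigma=1$ and
$\pm\re(e^{-i\theta}c)>0$,
\begin{equation}\label{eq:SG}
\cS_\theta\lambda_\tau(\alpha,\beta)=\cS_\theta\lambda_\infty(G_\pm\alpha,\beta/G_\pm),
\end{equation}
where $G_+$ is given by \eqref{eq:G} and $G_-(a,E)=1/G_+(-a,-E)$.
\end{cor}

\begin{proof}
Theorem \ref{sum} gives summability of one normalization, so it remains to sum
the factor $g$ in \eqref{eq:split}. By Binet's formula,
\[
\log G_+(s,0)=\int_0^\infty e^{-s\zeta}
\Bigl(\frac1\zeta-\frac1{2\sinh(\zeta/2)}\Bigr)\frac{d\zeta}\zeta\qquad(\re s>0).
\]
Also $W(s,0)$ is odd in $s$. Hence $\log g$ is summable uniformly for small $I$,
and its sum is $\log G_\pm(a+E,0)$. Adding $\eta(\vartheta_0-\vartheta_\infty)$
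gives $\log G_\pm(a,E)$. The case $\sigma=-1$ follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thB} and \ref{thC}]
By Lemma \ref{geom}, every point off the $P$-Stokes curves is $0$-regular. If
$\re c=0$, its trajectory tends to the end $0$ in an inner region and to the end
$\infty$ in an outer region. So Theorem \ref{thB} follows from Theorem \ref{sum}
and Corollary \ref{both}.

In an outer region, $\cS\Lambda_\infty$ is holomorphic for $c$ in a full
neighborhood of $c_0$, so $\cS\lambda_\infty$ does not jump. The right-hand side of
\eqref{eq:SG} then gives the analytic continuation of $\cS^\pm\lambda_\tau$. By
the reflection formula for $\Gamma$,
\begin{equation}\label{eq:jump}
G_+/G_-=1+e^{\pm2\pi i(a+E)}\qquad(\pm\im a>0).
\end{equation}
This proves (i). For (ii), exchange the roles of $\lambda_\tau$ and $\lambda_\infty$.
\end{proof}

\section{The connection formula on $P$-Stokes curves}

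\subsection{Transition maps}

Suppose that $\bL_0$ is summable at $p$ in two directions $\theta',\theta''$ with
$0<\theta'-\theta''<\pi$. The two sums have the same asymptotic expansion, whose
leading term is invertible in $(x,y)$. So
$(\cS_{\theta''}\bL_0)^{-1}\circ\cS_{\theta'}\bL_0$ is defined on a fixed bidisc. It
is ${\rm id}+O(\eta^{-n})$ for every $n$, as $\eta\to\infty$ in closed subsectors
of the common domain.

Written in the variables $(\alpha,\beta)$, this map is called the
\emph{transition from $\theta'$ to $\theta''$}. It is characterized by
$\cS_{\theta'}\lambda_\tau(\alpha,\beta)=\cS_{\theta''}\lambda_\tau(\tilde\alpha,\tilde\beta)$.
It preserves area, and it is independent of $t$ because both sides solve $\PII$.
By homogeneity it depends on $(c,\eta)$ only through $a$.

Let $H$ be a half-plane of Lemma \ref{geom} with a vertex $\tau$, and fix a branch
of $r$ on $H$. By \eqref{eq:phi}, $-\kappa/\phi\to60$ at $\tau$. For $p\in H$ put
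$\theta(p)=\arg(-\phi(p))$. The \emph{standard branches} for $\tau$ are defined by
\[
\psi(\tau)=0,\quad \arg\kappa-\theta\to0\ \text{ at }\tau,\quad
\delta=\frac{(\kappa/8)^{1/2}}{r\sinh\psi},\quad |\arg\eta+\theta|<\frac\pi2 .
\]
Adding $2\pi$ to $\theta$ changes the signs of both $\delta$ and $\eta^{1/2}$, and
leaves $\lambda_\tau$ unchanged. Since $u\delta^{-5}(\kappa/8)^{1/2}=\frac12\cosh\psi$,
for $\theta=0$ these are the branches of Theorem \ref{thD}. Let $T$ be the
transition from $\theta(p)+\varepsilon$ to $\theta(p)-\varepsilon$, for small
$\varepsilon>0$. It exists by Lemma \ref{geom}(iii) and Corollary \ref{both}.

\begin{lemm}\label{shape}
The map $T$ does not depend on $p\in H$ or on $a$. It has the form
\[
\tilde\alpha=\alpha+f_1(E,\beta),\qquad \tilde\beta=\beta+\beta^2f_2(E,\beta),
\]
where $f_1,f_2$ are holomorphic for $|E|<1/8$ and small $\beta$.
\end{lemm}

\begin{proof}
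Scale to $c=1$, so that $a=\eta$. Then $\theta(p)$ ranges over an interval
$|\theta-n\pi|<\pi/2$ with $n\in\mathbb Z$. By Lemma \ref{geom}(iii), $T$ is
locally constant in $p$. So its Taylor coefficients at $\alpha=\beta=0$ continue
to holomorphic functions of large $a$ in the sector $|\arg a+n\pi|\le2\pi/3$.

Summing \eqref{eq:m} with $m_0=1$ shows that $\mathcal B$ takes
$\cS_\theta\lambda_\tau(c;\alpha,\beta)$ to
$\cS_\theta\lambda_\tau(c-\eta^{-1};\alpha,\beta)$. Hence these coefficients have
period $1$ in $a$, and they extend to entire functions.

On the bidisc $|\alpha e^{\eta\phi}|,|\beta e^{-\eta\phi}|\le1/4$ we have
$|E|\le1/8$ and $x,y=O(\eta^{-3/8})$. So there $T$ changes $\alpha e^{\eta\phi}$
and $\beta e^{-\eta\phi}$ by $o(1)$. By Cauchy's estimates, the coefficients of
$\alpha^i\beta^j$ in $\tilde\alpha-\alpha$ and in $\tilde\beta-\beta$ are bounded by
\[
o(1)\,4^{i+j}|e^{\eta\phi}|^{i-j-1}\quad\text{and}\quad
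o(1)\,4^{i+j}|e^{\eta\phi}|^{i-j+1},
\]
respectively. We may take $p$ arbitrarily close to $\tau$, in any direction of
$H$. So each coefficient is $O(e^{\varepsilon'|a|})$ in the sector for every
$\varepsilon'>0$. The sector contains both ends of a period strip, so the
coefficient is constant. Since $\re(\eta\phi)<0$, the same bounds show that the
first constant vanishes for $i>j$ and the second for $i>j-2$. They also give the
stated convergence.
\end{proof}

Thus $T$ belongs to the group $\mathcal G$ of maps
$(E,\beta)\mapsto(E+O(\beta),\beta+O(\beta^2))$ that preserve $dE\wedge d\beta/\beta$.
For a unit $g(E)$ put $C_g(E,\beta)=(E,g(E)\beta)$ and $T_g=C_g^{-1}\circ T\circ C_g$.

\subsection{A functional equation for the transition map}

\begin{prop}\label{wall}
The map $T$ is the same for all $H$, $\tau$ and branches of $r$. For infinitely
many values of $q$ it satisfies
\begin{equation}\label{eq:pent}
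T_g\circ T=T_\gamma,\qquad g=\pm qe^{2\pi imE},\qquad
\gamma=(1+qe^{-2\pi isE})^{\pm1},
\end{equation}
with fixed $m\in\mathbb Z$, fixed $s\in\{1,-1\}$ and fixed signs.
\end{prop}

\begin{proof}
Let $c=1$. Let $\ell$ be an edge that issues from $\tau$, and put
$\theta_0=\arg(-\phi)$ on $\ell$. Take $\arg\eta=-\theta_0$ and
$q=e^{-2\pi|\eta|}$, which is one of $e^{\pm2\pi ia}$. At a point of $\ell$,
$\bL_0$ is summable in the directions $\theta_0\pm\pi/4$. So the transition $M$
between these directions is the same at nearby points on the two sides of $\ell$.

At such a point, lying in a half-plane $H$, $M$ is the composite of the
transitions across the non-summable directions in between, taken in decreasing
order. By Lemma \ref{geom}(iii), Theorem \ref{sum} and Corollary \ref{both}, there
are at most three:
\begin{itemize}
\item[(a)] the map $T$ of $(H,\tau)$;
\item[(b)] if $H$ is outer, the jump at $\theta_0$, which by \eqref{eq:SG} and
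\eqref{eq:jump} is $C_\gamma$, with $\gamma$ of the form in \eqref{eq:pent};
\item[(c)] if $H$ has a second vertex $\tau'$, the map $T$ of $(H,\tau')$, acting
on the parameters $(\alpha',\beta')$ of the standard branches for $\tau'$.
\end{itemize}
If $\ell$ is unbounded, then $\tau'$ lies behind $\tau$. Its standard branches have
the same $r$, and $\phi'=\phi-2\pi e^{i\theta_0}$. They change $\log\kappa$ by a
multiple of $2\pi i$ and $\delta$ at most by a sign. So $E'=E$ and $\beta'=g\beta$,
with $g$ of the form in \eqref{eq:pent}. If $\ell$ is bounded, then $r'=-r$ and
$\phi'=-\phi-2\pi e^{i\theta_0}$. So $E'=-E$ and $\beta'=\pm iqe^{\pi imE}\alpha$.

In either case Lemma \ref{shape} shows that (b) and (c) tend to the identity as
$q\to0$, uniformly on bounded sets of $(\alpha,\beta)$ with $|E|<1/16$. The
equality of the two factorizations of $M$ therefore extends analytically to a
neighborhood of $\alpha=\beta=0$ that does not depend on $q$. Letting $q\to0$, we
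find that the maps (a) on the two sides of $\ell$ agree. One turn around $\tau$
adds $5\pi$ to $\theta$, so both branches of $r$ are reached in this way. The
scaling by $e^{2\pi i}$ permutes the three $P$-turning points cyclically. This
proves the first assertion.

Now choose $\ell$ so that the half-plane on its right is outer with the single
vertex $\tau$. The half-plane on its left is then outer with two vertices, and the
jump (b) is the same on both sides. On the right, the direction (a) is smaller
than $\theta_0$, so $M=T\circ C_\gamma$. On the left, the directions (a), (c), (b)
are in decreasing order, so $M=C_\gamma\circ T_g\circ T$. This gives \eqref{eq:pent}.
\end{proof}

\subsection{Determination of the transition map}

We first look at the point $t=1$, $u\approx-c$, $r\approx-1$, for small $c$. At
$c=0$ it is $\theta$-regular for all $\theta\notin\pi\mathbb Z$, and both ends of
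its trajectory are the end $0$. By Theorem \ref{sum}, the transition $M$ from
$\pi/4$ to $-\pi/4$ is holomorphic in $c$ near $0$. We use the branches for which,
at $c=0$,
\begin{equation}\label{eq:c0}
\psi=\frac{\pi i}2,\qquad\delta=it^{1/4},\qquad
\Phi=-\tfrac23\eta t^{3/2}+E\log(8\eta t^{3/2}).
\end{equation}

\begin{lemm}\label{small}
We have $M=T\circ T_{g_0}$ with $g_0=-e^{-2\pi ia}$, and $f_1(0,0)=-i/(2\sqrt\pi)$.
\end{lemm}

\begin{proof}
For small $c>0$ the point has $v\approx-4c^2$, so it lies in an inner half-plane.
Let $\tau_\pm$ be the vertex for which $\psi\to\pm\pi i/2$ at the end. The
non-summable directions between $\pm\pi/4$ are those of
$-\phi_\pm=\frac23\mp\pi ic+O(c^2)$. Along the unbounded edge from $\tau_\pm$, the
quotient $-\kappa/\phi_\pm$ is real and nonzero by \eqref{eq:phi}, and it tends to
$12$ at the end $0$. So the standard value of $\arg\kappa$ at our point is close to
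$0$ for both vertices. Thus \eqref{eq:c0} is standard for $\tau_+$, while
$\delta_-=-\delta_+$ and $\phi_-=\phi_+-2\pi ic$. Hence $\beta_-=g_0\beta_+$ and
$M=T\circ T_{g_0}$. For fixed large $\eta$ this identity extends analytically to
all small $c$.

In particular,
\[
\cS_{\pi/4}\lambda_\tau(0,0)
=\cS_{-\pi/4}\lambda_\tau\bigl((1-e^{-2\pi ia})f_1(0,0),0\bigr).
\]
Differentiate in $c$ at $c=0$. The series $\dot\lambda=\partial_c\lambda_\tau(0,0)$
solves $d^2\dot\lambda/dt^2=\eta^2(t\dot\lambda+1)$, and at $t=1$ we obtain
\[
(\cS_{\pi/4}-\cS_{-\pi/4})\dot\lambda
=2\pi f_1(0,0)\,\eta^{1/2}e^{-2\eta/3}(1+o(1)).
\]
On the other hand, $\cS_\theta\dot\lambda=\eta\int_0^\infty e^{-\eta(w^3/3-tw)}dw$
along the path on which $w^3/3-tw\in e^{i\theta}\mathbb R_{\ge0}$. Indeed, this is a
Laplace integral in the direction $\theta$, and it solves the equation. For
$\theta=\pm\pi/4$ the path ends in the valley around $\arg w=\mp2\pi/3$. So the
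difference equals
$-2\pi i\eta^{2/3}{\rm Ai}(\eta^{2/3})\sim-i\sqrt\pi\,\eta^{1/2}e^{-2\eta/3}$.
\end{proof}

\begin{lemm}\label{dilog}
There is a holomorphic germ $h(E)$ with $h(0)=2\sqrt\pi s$ such that $T$ is given by
\begin{equation}\label{eq:K}
\tilde E=E+\frac s{2\pi i}\log\bigl(1+\beta h(E)\bigr),\qquad
\tilde\beta\,h(\tilde E)=\beta\,h(E).
\end{equation}
\end{lemm}

\begin{proof}
Define $h$ by writing the first component of $T$ as
$E+\frac s{2\pi i}h(E)\beta+O(\beta^2)$. Then $h(0)=4\pi isf_1(0,0)=2\sqrt\pi s\neq0$.
The coefficient of $\beta$ in \eqref{eq:pent} gives $\gamma=1+g$. Hence
$g=qe^{-2\pi isE}$.

Let $K\in\mathcal G$ be the map \eqref{eq:K}. In the coordinates $g$ and
$b=\beta h(E)$ it is $(g,b)\mapsto(g/(1+b),b)$. Both $K_g\circ K$ and $K_{1+g}$
send $(g,b)$ to
\[
\Bigl(\frac g{1+b+gb},\ \frac{b(1+b+gb)}{1+b}\Bigr).
\]
So $K$ also solves \eqref{eq:pent}.

Let ${\mathcal G}_n\subset\mathcal G$ consist of the maps with
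$\tilde E=E+e_n(E)\beta^n+\cdots$ and $\log(\tilde\beta/\beta)=b_n(E)\beta^n+\cdots$.
Preservation of area gives $nb_n=-e_n'$, so $e_n$ determines the class modulo
${\mathcal G}_{n+1}$. The group ${\mathcal G}_n/{\mathcal G}_{n+1}$ is central in
${\mathcal G}/{\mathcal G}_{n+1}$, and conjugation by $C_g$ multiplies $e_n$ by $g^n$.
Write $T=K\circ U$, so that $U\in{\mathcal G}_2$. If $U\in{\mathcal G}_n$ with
$n\ge2$, then \eqref{eq:pent} gives $(1+g^n)e_n=(1+g)^ne_n$. Hence $e_n=0$ and
$U\in{\mathcal G}_{n+1}$. By induction $U$ is the identity.
\end{proof}

It remains to find $s$ and $h$. We use the Ablowitz--Segur connection formula,
which is proved, for instance, in \cite{DZ,BCLM}.

\begin{theo}[\cite{DZ,BCLM}]\label{AS}
Let $0<k<1$, and define $d>0$ by $d^2=-\pi^{-1}\log(1-k^2)$. The equation
$w''=2w^3+Xw$ has a unique solution $w_k$ with $w_k(X)\sim k\,{\rm Ai}(X)$ as
$X\to+\infty$. As $X\to+\infty$,
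\[
w_k(-X)=\frac d{X^{1/4}}\sin\Bigl(\tfrac23X^{3/2}-\tfrac{d^2}2\log(8X^{3/2})
+\arg\Gamma\bigl(1+\tfrac{id^2}2\bigr)+\tfrac\pi4\Bigr)+o(X^{-1/4}).
\]
\end{theo}

The uniqueness comes from the Volterra equation at $+\infty$, so it holds among
complex solutions as well.

\begin{proof}[Proof of Theorem \ref{thD}]
Take $c=0$, $\alpha=0$ and $\beta=k/(2\sqrt\pi)$, with small $k>0$. Then $g_0=-1$.
By Lemmas \ref{small} and \ref{dilog}, $(\tilde\alpha,\tilde\beta)=M(0,\beta)$ is
small and satisfies
\begin{equation}\label{eq:Mk}
\tilde E=\frac s{2\pi i}\log(1-k^2)=\frac{isd^2}2,\qquad
\tilde\beta\,h(\tilde E)=\beta\,h(0).
\end{equation}
By homogeneity, the function
\[
w=\eta^{1/3}\cS_{\pi/4}\lambda_\tau(0,\beta)
=\eta^{1/3}\cS_{-\pi/4}\lambda_\tau(\tilde\alpha,\tilde\beta)
\]
depends only on $\hat t=\eta^{2/3}t$, and it solves $w''=2w^3+\hat tw$. We keep
$t=1$ and move $\eta$. Note that $\Lambda_0$ is odd in $(x,y)$ when $c=0$.

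Continue the first expression along a large circle to $\arg\eta=-\pi$, raising
$\theta$ to $3\pi/4$, and then along this ray to infinity. For small $k$, $(x,y)$
stays in the bidisc of summability. By \eqref{eq:c0},
\[
w\sim-i\beta\,\hat t^{-1/4}\exp\bigl(\tfrac23\hat t^{3/2}\bigr)
\qquad(\arg\hat t=-2\pi/3).
\]
By uniqueness, $w(\hat t)=e^{-\pi i/3}w_k(e^{2\pi i/3}\hat t)$.

Continue the second expression in the same way to the ray $\arg\eta=\pi/2$. There
$\hat t=e^{\pi i/3}X$ with $X>0$, and $e^{\pm\Phi}$ is bounded. We obtain
\[
e^{-\pi i/3}w_k(-X)
=-ie^{-\pi i/12}X^{-1/4}\bigl(\tilde\alpha e^{\Phi}+\tilde\beta e^{-\Phi}+o(1)\bigr),
\]
\[
-\Phi=i\Bigl(\tfrac23X^{3/2}-\tfrac{sd^2}2\log(8X^{3/2})\Bigr)+\tfrac{s\pi d^2}4 .
\]
Comparison with Theorem \ref{AS} gives $s=1$ and
\[
\tilde\beta=\tfrac d2\,e^{-\pi d^2/4}e^{i\arg\Gamma(1+\tilde E)}
=\beta\,\Gamma(1+\tilde E).
\]
Here we used $|\Gamma(1+id^2/2)|^2=\pi d^2e^{-\pi d^2/2}/k^2$. By \eqref{eq:Mk},
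$h(E)=2\sqrt\pi/\Gamma(1+E)$ on a segment of the imaginary axis, and hence
identically. So $T$ is the map \eqref{eq:D}.

Finally let $\re c\neq0$. A $P$-Stokes curve $\ell$ from $\tau$ lies in a
half-plane with vertex $\tau$, where it is the ray $\theta(p)=0$. Just to its right
we have $\theta(p)<0$, so $\cS_0=\cS_{\varepsilon}$. Just to its left we have
$\cS_0=\cS_{-\varepsilon}$. The two sums are therefore related by $T$. This proves
\eqref{eq:D} near $\alpha=\beta=0$, and by analytic continuation on the whole
bidisc on which the transition is defined.
\end{proof}

\appendix
\section{Birkhoff normal form for fixed $t$}

The following lemma is classical (cf.\ \cite{Mo}). We include a proof because we
need the symmetry and the dependence on parameters.

\begin{lemm}\label{birk}
Let $f=XY+\epsilon_3(X+Y)^3+\epsilon_4(X+Y)^4$ and $\iota(X,Y)=(Y,X)$. There is a
unique area-preserving holomorphic germ $B$, tangent to the identity and commuting
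with $\iota$, such that $f\circ B$ is a function $k(XY)$. It is holomorphic in
$(\epsilon_3,\epsilon_4)$, and it is the identity when $\epsilon_3=\epsilon_4=0$. We have
\[
k(I)=I+\sum_{n\ge2}k_nI^n,\qquad k_2=6\epsilon_4-30\epsilon_3^2,
\]
where $k_n$ is a homogeneous polynomial of degree $n-1$ in $(\epsilon_3^2,\epsilon_4)$.
\end{lemm}

\begin{proof}
By the Morse lemma with parameters, there are coordinates tangent to the given ones
in which $f=XY$. In them the area form is $\varrho\,dX\wedge dY$ with $\varrho(0)=1$.
Write $\varrho=\varrho_0(XY)+L\varrho_1$ with $\varrho_1(0)=0$. The flow of
$-\varrho_1(\varrho_0+sL\varrho_1)^{-1}L$, $0\le s\le1$, preserves $XY$ and pulls the
form back to $\varrho_0\,dX\wedge dY$. Multiplying both coordinates by
$(I^{-1}\int_0^I\varrho_0)^{1/2}$, with $I=XY$, makes the form standard. This gives
a map $B$ with all the required properties except the symmetry.

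Comparing weights as in Lemma \ref{uniq}, we see that two such maps differ by some
$\Rot_g$ with $g(0)=1$. In particular $\iota B\iota=B\circ\Rot_g$, and
$B\circ\Rot_{\sqrt g}$ is the only choice that commutes with $\iota$. Uniqueness,
applied to dilations of $(X,Y)$, gives the homogeneity of $k_n$. Finally,
second-order averaging gives $k_2I^2=[f_4]-\frac12\partial_I[f_3^2]$. Here $f_3$
and $f_4$ are the cubic and quartic parts of $f$, and brackets denote the part of
weight $0$. Since $[f_4]=6\epsilon_4I^2$ and $[f_3^2]=20\epsilon_3^2I^3$, the value
of $k_2$ follows.
\end{proof}

\end{document}
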